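\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{key-lemma}[theorem]{Key Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\HHH}{\overline{\mathbb{H}}{}^2}
\newcommand{\QQQ}{\hat{\mathbb{Q}}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QF}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hol}{\operatorname{hol}}

\begin{document}

\title[The boundary of quasifuchsian space]
{The boundary of the quasifuchsian space of the once-punctured torus has measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

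\begin{abstract}
We prove that the Bers and Maskit embeddings of the Teichm\"uller space
of the once-punctured torus are H\"older continuous up to the boundary.
Hence their boundary curves have Hausdorff dimension less than $2$ and area zero.
We also prove that the boundary of the quasifuchsian space
is a null set in the character variety.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Bers \cite{Bers1} realized Teichm\"uller space as a bounded domain
in a complex vector space, with Kleinian groups as boundary points.
For the once-punctured torus this domain is planar,
and Minsky \cite{Minsky} proved that its boundary is a Jordan curve.
The curve is very irregular, as the pictures in \cite{KSWY, MSW} show.
Cusp groups are dense in it by McMullen \cite{McMullen1},
and Miyachi \cite{Miyachi} proved that it is not a quasicircle.
The full deformation space is not even locally connected,
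by Bromberg \cite{Bromberg}.

How large are these boundaries?
This is the Kleinian counterpart of the problem of the area
of the boundary of the Mandelbrot set,
a set which has dimension $2$ by Shishikura \cite{Shishikura}.
The answer also decides whether the boundary of quasifuchsian space
can be neglected in the ergodic theory of the mapping class group action
(see \cite{Goldman, Souto-Storm} and the survey \cite{CMS}).
To our knowledge, it was not known for any surface
whether a Bers boundary, or the boundary of quasifuchsian space, has measure zero.
The closest results are the inflexibility theorems of
McMullen \cite{McMullen2} and Brock and Bromberg \cite{Brock-Bromberg}.
They show that a deformation of an end decays exponentially
with distance in the $3$-manifold,
but that distance need not grow with the amount of twisting.
The resulting hyperbolicity at fixed points of pseudo-Anosov maps
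is studied in \cite{Cantat, McMullen2}.

We settle both questions for the once-punctured torus
(Theorems~\ref{Main1} and \ref{Main2}).
The method starts from the work of Lee and Sakuma \cite{Lee-Sakuma},
who, following Bowditch \cite{Bowditch1, Bowditch2},
compute the cusp shape of a $2$-bridge link by adding the edge terms of a Markoff map
along the chain of Farey triangles that encodes the canonical triangulation.
We differentiate the edge relation and add along the same kind of chain.
The logarithmic derivatives of three traces span a Euclidean triangle.
At each step its signed area changes by a nonnegative multiple
of the height of the corresponding cusp triangle,
and so the area is monotone.
This gives exponential decay in the Teichm\"uller metric itself,
with no restriction on the twisting.
The positivity is of the type found by Neumann and Zagier \cite{Neumann-Zagier},
and its use is a discrete analogue of the $L^2$ argument in \cite{Brock-Bromberg}.
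Our final density argument is modelled on the classical one for hyperbolic sets
\cite{Bowen-Ruelle}.

Section~\ref{sec:statement} contains the precise statements.
In Section~\ref{sec:Markoff}, we derive the area identity.
In Section~\ref{sec:canonical}, we collect what we need about
end invariants and canonical decompositions.
Theorem~\ref{Main1} is proved in Section~\ref{sec:proof},
and the estimates are applied to Theorem~\ref{Main2} in Section~\ref{sec:application}.
Section~\ref{sec:discussion} describes what remains open.

\section{Statement of the main results}
\label{sec:statement}

Let $T$ be the once-punctured torus.
Its essential simple loops are indexed by their slopes
$s\in\QQQ=\mathbb{Q}\cup\{\infty\}$,
which are the vertices of the Farey tessellation of the upper half plane $\HH$.
We identify $\HH$ with the Teichm\"uller space of $T$,
so that the loop of slope $s$ is pinched at $s\in\partial\HH$.
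We write $d$ for the hyperbolic distance.

Let $\XX$ be the smooth complex surface of conjugacy classes of irreducible
representations $\pi_1(T)\to PSL(2,\CC)$ which send the peripheral loop to a parabolic.
The discrete faithful ones form a closed subset $\DD$,
and the quasifuchsian ones form an open subset $\QF$.
Each point of $\DD$ has an ordered pair of end invariants in
\[
\EE=(\HHH\times\HHH)-\{(\nu,\nu)\mid \nu\in\partial\HH\}.
\]
An invariant in $\HH$ is a conformal structure at infinity,
a rational one is the slope of an accidental parabolic,
and an irrational one is an ending lamination.

\begin{theorem}[Minsky {\cite[Theorems A and B]{Minsky}}]
\label{Minsky}
The end invariants determine the representation,
and the resulting map $F:\EE\to\DD$ is a continuous bijection.
\end{theorem}

The map $F$ sends $\HH\times\HH$ onto $\QF$.
It is holomorphic in $Y\in\HH$ and antiholomorphic in $X\in\HH$,
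where $(X,Y)$ denotes its argument.

For $X\in\HH$, the {\it Bers embedding} $b_X:\HH\to\CC$
assigns to $Y$ the Schwarzian derivative
of the projective structure which $F(X,Y)$ induces on the end $X$.
Here $\CC$ is the line of integrable holomorphic quadratic differentials on that end.
The map $b_X$ is bounded and univalent, and its image $B_X$ is the {\it Bers slice}.
The {\it Maskit embedding} $m:\HH\to\CC$ assigns to $Y$
the trace of the loop of slope $0$ in $F(\infty,Y)$,
with the sign chosen continuously.
It is also univalent.

\begin{theorem}
\label{Main1}
There are constants $\eta>0$ and $d_0<2$ for which the following hold.
\begin{enumerate}
\item For every $X\in\HH$, the map $b_X$ is $\eta$-H\"older continuous
in the Euclidean metric of the disk model of $\HH$.
The map $m$ is $\eta$-H\"older continuous on Euclidean bounded subsets of $\HH$.
\item The boundary of every Bers slice, and that of the Maskit slice $m(\HH)$,
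has Hausdorff dimension at most $d_0$. In particular it has area zero.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{Main2}
The set $\partial\QF=\DD-\QF$ has Lebesgue measure zero in $\XX$.
\end{theorem}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$,
and $A\asymp B$ if $A\lesssim B\lesssim A$.
Constants are universal unless we say otherwise.

\section{Markoff maps and their derivatives}
\label{sec:Markoff}

Lift a point of $\XX$ to $SL(2,\CC)$,
and let $\phi(s)$ be the trace of the loop of slope $s$.
Then $\phi$ is a {\it Markoff map} \cite{Bowditch2}.
This means that if $\langle s_0,s_1,s_2\rangle$ and $\langle s_1,s_3,s_2\rangle$
are adjacent Farey triangles and $\phi_i=\phi(s_i)$, then
\begin{equation}
\label{Markoff}
\phi_0^2+\phi_1^2+\phi_2^2=\phi_0\phi_1\phi_2,\qquad
\phi_0+\phi_3=\phi_1\phi_2,\qquad
\phi_0\phi_3=\phi_1^2+\phi_2^2 .
\end{equation}
Changing the lift only changes signs.
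On $\DD$ we have
\begin{equation}
\label{Shimizu}
|\phi(s)|\ge 1\qquad (s\in\QQQ).
\end{equation}
Indeed, the group has a discrete extension of index $2$ which contains $z\mapsto z+1$
and an involution whose isometric circle has radius $1/|\phi(s)|$
(see \cite[Section 4]{Lee-Sakuma}), and Shimizu's lemma applies.

We list the vertices of each Farey triangle in a fixed cyclic order of $\partial\HH$,
to be chosen in Section~\ref{sec:canonical}.
Let $\sigma=\langle s_0,s_1,s_2\rangle$, and assume $\phi_0\phi_1\phi_2\ne0$.
The {\it complex probabilities} $\psi_i=\phi_i^2/(\phi_0\phi_1\phi_2)$ add up to $1$,
and they determine the point of $\XX$. Therefore
\[
z_\sigma=\bigl(\log(\phi_1/\phi_0),\ \log(\phi_2/\phi_0)\bigr)
\]
is a local coordinate system on $\XX$.

For a tangent vector $v$, let $u_s(v)$ be the derivative of $\log\phi(s)$ along $v$.
Write $u_i=u_{s_i}(v)$ and $u_i'=u_{s_i}(v')$, and define
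\begin{align*}
|v|_\sigma^2&=|u_1-u_0|^2+|u_2-u_1|^2+|u_0-u_2|^2,\\
\omega(v,v')&=(u_1-u_0)(u_2'-u_0')-(u_2-u_0)(u_1'-u_0'),\\
\Phi_\sigma(v)&=\im\bigl((u_1-u_0)\overline{(u_2-u_0)}\bigr).
\end{align*}
These are invariant under cyclic permutations of the vertices.
The $2$-form $\omega$ is nondegenerate,
and $\Phi_\sigma(v)$ is twice the signed area of the triangle with vertices $u_0,u_1,u_2$.

Differentiating $\psi_0+\psi_1+\psi_2=1$ gives
\begin{equation}
\label{u0}
u_0=(2\psi_1-1)(u_1-u_0)+(2\psi_2-1)(u_2-u_0).
\end{equation}
The two coefficients add up to $-2\psi_0$.
So if $1\le|\phi_i|\le M$ for $i=0,1,2$, then the norm of each linear form $u_{s_i}$
with respect to $|\cdot|_\sigma$ lies between two positive constants depending only on $M$.

Let $e=\langle s_1,s_2\rangle$ be a Farey edge,
directed from $\sigma=\langle s_0,s_1,s_2\rangle$ to $\sigma'=\langle s_1,s_3,s_2\rangle$.
Put
\[
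w_e=\frac{\phi_2^2}{\phi_1^2+\phi_2^2}=\frac{\psi_2}{\psi_1+\psi_2},
\qquad t_e(v)=u_2-u_1 .
\]
The diagonal exchange across $e$ spans an ideal tetrahedron,
which meets the cusp in a triangle with sides $\psi_1$, $\psi_2$ and $\psi_1+\psi_2$
(see \cite[Sections 4 and 5]{Lee-Sakuma}).
Thus $\im w_e$ is the signed height of this triangle when its base is scaled to length $1$.

\begin{lemma}
\label{flux}
Suppose $\phi_0\phi_1\phi_2\phi_3\ne 0$.
Then $\sigma$ and $\sigma'$ define the same form $\omega$, and
\[
\Phi_{\sigma'}(v)-\Phi_\sigma(v)=2\,\im(w_e)\,|t_e(v)|^2 .
\]
\end{lemma}

\begin{proof}
Put $t=t_e(v)$. The logarithmic derivative of the last equation in \eqref{Markoff} is
\[
(u_0-u_1)+(u_3-u_1)=2w_e t .
\]
Hence $t\wedge(u_0-u_1)=(u_3-u_1)\wedge t$, which is the first assertion.
The second follows from $\Phi_\sigma(v)=-\im(\bar t(u_0-u_1))$
and $\Phi_{\sigma'}(v)=\im(\bar t(u_3-u_1))$.
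\end{proof}

We set $\Phi_e=(\Phi_\sigma+\Phi_{\sigma'})/2$.
This Hermitian form vanishes on the line $t_e=0$.

\section{End invariants and the canonical decomposition}
\label{sec:canonical}

The group $PGL(2,\ZZ)$ acts on $\HH$ by isometries.
For $g$ in this group, $F(gX,gY)$ is obtained from $F(X,Y)$
by changing the marking by $g$, followed by complex conjugation if $\det g=-1$.
This operation preserves the norms, $|\omega|$, the forms $\Phi$ and the numbers $\im w_e$.
The complex conjugate of $F(X,Y)$ is $F(Y,X)$,
and this operation changes the signs of $\Phi$ and $\im w_e$.

The {\it center} of a Farey edge is the point corresponding to $i\in\langle0,\infty\rangle$.
When $X\in\HH$, we denote by $\partial_X$ the image under the derivative of $F$
of a hyperbolic unit vector at $X$, and we define $\partial_Y$ in the same way.

\begin{lemma}
\label{compact}
For each $R$ there is $C$ with the following property.
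Suppose that the geodesic $[X,Y]$ passes within distance $R$ of the center of a Farey edge,
and let $\sigma$ be a triangle containing that edge.
Then $1\le|\phi|\le C$ at the vertices of $\sigma$.
Moreover $|\partial_X|_\sigma\le C$ if $X\in\HH$,
and $|\partial_Y|_\sigma\le C$ if $Y\in\HH$.
\end{lemma}

\begin{proof}
We may assume that the edge is $\langle 0,\infty\rangle$.
The pairs whose geodesic meets the closed ball of radius $R+1$ about $i$
form a compact subset of $\EE$,
on which the traces are bounded by Theorem~\ref{Minsky}.
This set contains the pairs obtained by moving $X$ or $Y$ a distance at most $1$.
Now use \eqref{Shimizu} and Cauchy's estimate.
\end{proof}

Minsky's pivot theorem \cite[Theorem 4.1]{Minsky} says that
if the loop of slope $\infty$ is short in $F(X,Y)$ and has complex length $l$,
then $2\pi i/l$ is within bounded hyperbolic distance of $Y-\bar X+i$.
By Theorem~\ref{Minsky}, the loop is short when $X$ stays in a compact subset of
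$\HHH-\{\infty\}$ and $|Y|$ is large.
Under these conditions we therefore have
\begin{equation}
\label{pivot}
|\phi(\infty)^2-4|\lesssim |Y|^{-2},
\end{equation}
with a constant depending on the compact set.

We also quote the following part of the description of the canonical decomposition.
It extends J\o rgensen's theory (see \cite{ASWY}) to boundary groups.

\begin{theorem}[Akiyoshi \cite{Akiyoshi}, Gu\'eritaud \cite{Gueritaud}]
\label{positive}
Let $\nu^-,\nu^+\in\partial\HH$ be distinct.
In $F(\nu^-,\nu^+)$, the ideal tetrahedra corresponding to the Farey edges
which separate $\nu^-$ from $\nu^+$ are nondegenerate and coherently oriented.
\end{theorem}

In other words, if such an edge $e$ is directed from $\nu^-$ to $\nu^+$, then $\im w_e\ne0$.
By continuity of $F$ and equivariance, the sign is the same in all cases.
Reversing the cyclic order replaces $w_e$ by $1-w_e$.
We choose the order for which $\im w_e>0$.

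\begin{lemma}
\label{closed-positive}
Let $e$ be a directed Farey edge.
Suppose that $\nu^-$ lies in the closed arc of $\partial\HH$ behind $e$,
that $\nu^+$ lies in the closed arc ahead of $e$, and that $\nu^-\ne\nu^+$.
Then $\im w_e\ge0$ at $F(\nu^-,\nu^+)$.
The inequality is strict unless $\nu^-$ and $\nu^+$ are the two endpoints of $e$.
\end{lemma}

\begin{proof}
The weak inequality follows by continuity.
Suppose that an endpoint of $e$ is an end invariant.
We may assume that it is $\infty$, that $e=\langle0,\infty\rangle$,
and that $\phi(\infty)=2$.
By \eqref{Markoff} we have $\phi(k)=y\pm2ik$ for $k\in\ZZ$,
where $y=\phi(0)$ and the sign is fixed.

If $y$ were purely imaginary, the complex probabilities would be real.
Then $F(\nu^-,\nu^+)=F(\nu^+,\nu^-)$, contrary to Theorem~\ref{Minsky}. Thus
\begin{equation}
\label{real-part}
\re y\ne 0 .
\end{equation}
If $y$ is real, then $\phi(-k)=\overline{\phi(k)}$,
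so the reflection in $e$ fixes both end invariants, and they are $0$ and $\infty$.
In every other case $y^2$ is not real, and hence $\im w_e\ne0$.
\end{proof}

\begin{lemma}
\label{cusp}
Let $e=\langle0,\infty\rangle$, and let $\sigma$ be a triangle containing $e$.
There are $c,C>0$ and neighborhoods
$U^-$ of $[-1,0]\times\{\infty\}$ and $U^+$ of $\{\infty\}\times[0,1]$ in $\EE$
such that every tangent vector $v$ at $F(X,Y)$ satisfies
\begin{align*}
\Phi_e(v)&\le -c|v|_\sigma^2+C|u_\infty(v)|^2 &&\text{if }(X,Y)\in U^-,\\
\Phi_e(v)&\ge c|v|_\sigma^2-C|u_\infty(v)|^2 &&\text{if }(X,Y)\in U^+.
\end{align*}
\end{lemma}

\begin{proof}
The second inequality follows from the first by applying $z\mapsto-\bar z$
and interchanging the ends.
By compactness, it suffices to show that $\Phi_e(v)<0$
when $X\in[-1,0]$, $Y=\infty$, $v\ne0$ and $u_\infty(v)=0$.

Take $\phi(\infty)=2$ and put $y_k=\phi(k)=y_0\pm 2ik$.
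Differentiating the Markoff equation shows that
the derivative of $y_k$ along $v$ is a number $b\ne0$ independent of $k$.
So the value of $\Phi$ at $v$ for the triangle with vertices $\infty,k,k+1$ is
\[
\pm\im\bigl(u_k(v)\overline{u_{k+1}(v)}\bigr)
=\pm\frac{2|b|^2\re y_0}{|y_ky_{k+1}|^2}.
\]
These numbers are nonzero by \eqref{real-part}, and they tend to $0$ as $k\to\infty$.
By Lemmas~\ref{flux} and \ref{closed-positive}, they are nondecreasing for $k\ge-1$.
Hence they are negative for $k\ge -1$, and $\Phi_e(v)$ is the mean of the first two.
\end{proof}

\section{Proof of Theorem~\ref{Main1}}
\label{sec:proof}

Let $\ell$ be an oriented geodesic in $\HH$ with irrational endpoints.
The chain of Farey triangles crossed by $\ell$ divides into {\it fans},
which are the maximal runs of triangles in which $\ell$ turns around the same vertex.
Let $e_j$ be the edge at which the $j$-th fan begins,
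$\sigma_j$ its first triangle, and $a_j\ge1$ its number of triangles.
There is $g_j\in PGL(2,\ZZ)$ which sends $e_j$ to $\langle0,\infty\rangle$,
$e_{j+1}$ to $\langle a_j,\infty\rangle$,
and the endpoints of $\ell$ into $[-1,0]$ and $[a_j,a_j+1]$.
We call $g_j$ the {\it normalization} of the fan, and we abbreviate
\[
|v|_j=|v|_{\sigma_j},\qquad \Phi_j=\Phi_{e_j}.
\]
The same definitions apply, for $j\ge0$,
when the first endpoint of $\ell$ is rational and $g_0$ sends it to $0$.

We say that the $j$-th fan is {\it $\delta$-deep} for $(X,Y)\in\EE$
if $g_jX$ and $g_jY$ are within Euclidean distance $\delta$
of $[-1,0]$ and $[a_j,a_j+1]$, respectively.
Both main theorems rest on the following lemma.

\begin{key-lemma}
\label{key}
There are $\delta,c>0$ and $0<\kappa\le1$ with the following property.
Suppose that the fans $j,\dots,k-1$ are $\delta$-deep for $(X,Y)$,
and let $v$ be a tangent vector at $F(X,Y)$.
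\begin{enumerate}
\item For $j\le n<k$ we have
$\Phi_{n+1}(v)-\Phi_n(v)\ge c\,(|v|_n^2+|v|_{n+1}^2)$.
\item If $\Phi_j(v)\ge0$, then
$|v|_k\ge c\,|v|_j\prod_{n=j}^{k-1}(1+a_n)^\kappa$.
\end{enumerate}
\end{key-lemma}

From now on, deep means $\delta$-deep for this $\delta$.
Let $p_j$ be the point of $\ell$ nearest to the center of $e_j$.
In the normalization $g_j$, the centers of $e_j$ and $e_{j+1}$ are $i$ and $a_j+i$,
and $\ell$ is a semicircle from $[-1,0]$ to $[a_j,a_j+1]$.
The following facts can be read off from this picture.
\begin{enumerate}
\item[(a)] The points $p_j$ occur in order along $\ell$,
each within a bounded distance of the center of $e_j$,
and $d(p_j,p_{j+1})\le 2\log(1+a_j)$.
\item[(b)] There is $R$ such that the $j$-th fan is deep for $(X,Y)$ whenever
$X,Y$ lie in the closure of $\ell$,
$X$ is at least $R$ before $p_j$, and $Y$ is at least $R$ after $p_{j+1}$.
\item[(c)] If $Z\in[p_j,p_{j+1}]$ is at distance $t$ from the nearer endpoint,
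then $\im g_jZ\asymp e^t$.
If $Z\in\ell$ lies after $p_j$, then $|g_jZ|\gtrsim e^{L/2}$,
where $L=\min\{d(p_j,Z),d(p_j,p_{j+1})\}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{Main1} assuming Key Lemma~\ref{key}]
We begin with the Bers slice.
Fix $X\in\HH$, and let constants depend on $X$ in Steps 1--3.
Put $K=|\omega(\partial_X,\partial_Y)|$.
Lemma~\ref{compact}, applied to a fixed edge, gives $K\lesssim 1$.
We shall prove
\begin{equation}
\label{K}
K\lesssim e^{-\kappa\, d(X,Y)/6}.
\end{equation}
By continuity we may assume that the geodesic $\ell$ through $X$ and $Y$
has irrational endpoints.
Let $j_0$ be the least index for which $p_{j_0}$ is at least $R$ after $X$.
Let $j_1$ be the greatest index for which $p_{j_1}$ is at least $R$ before $Y$.

{\it Step 1: the deep fans.}
Suppose $j_0<j_1$, and put $D=d(p_{j_0},p_{j_1})$.
Apply Key Lemma~\ref{key}(2) to a nonzero vector with $\Phi_{j_0}=0$.
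By (a) and (b), the identity map from $|\cdot|_{j_0}$ to $|\cdot|_{j_1}$
has norm $\Lambda\gtrsim e^{\kappa D/2}$.
Choose a basis which is orthonormal for $|\cdot|_{j_0}$ and orthogonal for $|\cdot|_{j_1}$,
and whose first vector is expanded by $\Lambda$.
By Lemma~\ref{compact}, the vectors $\partial_X$ and $\partial_Y$ are bounded in both norms.
So their first coordinates are $O(1/\Lambda)$ and their second coordinates are $O(1)$.
Hence $K\lesssim e^{-\kappa D/2}$.

{\it Step 2: a single fan.}
Let $L_j$ be the length of $[p_j,p_{j+1}]\cap[X,Y]$.
We claim that $K\lesssim e^{-L_j}$ for every $j$.
We may assume that $L_j$ is large.
The imaginary part is bounded on the $PGL(2,\ZZ)$-orbit of $X$.
So, by (c), the point $X$ lies before $p_j$ or within a bounded distance of it.
Thus $g_jX$ lies in a fixed compact subset of $\HHH-\{\infty\}$,
and $|g_jY|\gtrsim e^{L_j/2}$.

Work in the normalization $g_j$.
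The bound \eqref{pivot} persists when $X$ and $Y$ are moved a distance at most $1$.
Hence Cauchy's estimate gives
\[
|u_\infty(\partial_X)|+|u_\infty(\partial_Y)|\lesssim e^{-L_j}.
\]
By Lemma~\ref{compact} and \eqref{u0},
the two vectors are bounded for $|\cdot|_j$
and the norm of the linear form $u_\infty$ is bounded below.
Taking $u_\infty$ as one of two coordinates, we obtain the claim.

{\it Step 3: the Bers slice.}
Apart from its two end segments of length $R$,
the segment $[X,Y]$ is covered by the intervals $[p_j,p_{j+1}]$ with $j_0-1\le j\le j_1$.
So $d(X,Y)\le 2R+L_{j_0-1}+D+L_{j_1}$, where $D=0$ if $j_0\ge j_1$.
Steps 1 and 2 now give \eqref{K}.

Consider the projective structures on $T$ given by pairs $(X',q)$,
where $q$ is an integrable holomorphic quadratic differential on the end $X'$.
The holonomy map $\hol$ from this space to $\XX$ is a local biholomorphism
\cite{Hejhal, Luo}, and $F(X',Y)=\hol(X',b_{X'}(Y))$.
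The compact set $\{X\}\times\overline{B_X}$ is mapped into $\DD$,
where $\omega$ is nondegenerate.
So on this set $\hol^*\omega=h\,d\bar X'\wedge dq$ with $|h|\asymp1$, and therefore
\[
|b_X'(Y)|\im Y\asymp K .
\]
In a disk coordinate $\zeta$ centered at $X$, the estimate \eqref{K} becomes
$|db_X/d\zeta|\lesssim(1-|\zeta|)^{\kappa/6-1}$.
By the Hardy--Littlewood theorem, $b_X$ is H\"older continuous with exponent $\eta=\kappa/6$.

{\it Step 4: the Maskit slice.}
Let $X=\infty$ and $Y=\nu+i\tau$, with $\tau$ small.
Since $m(Y+1)=m(Y)\pm2i$, we may assume by continuity that $\nu\in(0,1)$ is irrational.
Let $\ell$ be the vertical geodesic from $\infty$ to $\nu$,
with $e_0=\langle0,\infty\rangle$ and $g_0(z)=1/\bar z$.
The vector $v=\partial_Y$ satisfies $u_\infty(v)=0$,
so $\Phi_0(v)\ge0$ by Lemma~\ref{cusp}.

Let $k$ be the greatest index for which $p_k$ is at least $R$ before $Y$.
By Key Lemma~\ref{key}, we have $\Phi_k(v)\ge0$ and
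$|v|_0\lesssim e^{-\kappa d(p_0,p_k)/2}|v|_k$.
Put $L=d(p_k,Y)$. We claim that $|v|_k\lesssim e^{-L}$.
For bounded $L$ this is Lemma~\ref{compact}.
For large $L$, fact (c) gives $|g_kY|\gtrsim e^{L/2}$, so $(g_kX,g_kY)\in U^-$.
In the normalization $g_k$, Lemma~\ref{cusp} and \eqref{pivot} then give
$|v|_k\lesssim|u_\infty(v)|\lesssim e^{-L}$.
Since $d(p_0,Y)=-\log\tau+O(1)$, we conclude that
\[
|m'(Y)|\,\tau\lesssim|v|_0\lesssim\tau^{\kappa/2}.
\]
This completes the proof of (1).

{\it Step 5: the dimension.}
Jones and Makarov \cite{Jones-Makarov} proved that
if a univalent map of the disk is $\alpha$-H\"older continuous,
then the boundary of its image has dimension at most $2-c_0\alpha$,
where $c_0>0$ is absolute.
Apply this to $b_X$, and to the restrictions of $m$ to half disks with diameters in $\mathbb{R}$.
The Riemann map onto a half disk is $\frac12$-H\"older continuous,
so (2) holds with $d_0=2-c_0\eta/2$.
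\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{key}]
Consider one deep fan, with index $n$, in its normalization.
Put $a=a_n$, $x=\phi(\infty)$ and $y_r=\phi(r)$.
If $\delta\le 1/4$, the geodesic $[X,Y]$ passes within a bounded distance
of the centers of $e_n$ and $e_{n+1}$.
So, by Lemma~\ref{compact}, the traces at the triangles adjacent to these edges are bounded.
In particular $|\Phi_n(v)|\lesssim|v|_n^2$ and $|\Phi_{n+1}(v)|\lesssim|v|_{n+1}^2$.
We shall prove (1) together with the implication
\begin{equation}
\label{gain}
\Phi_n(v)\ge0\quad\Longrightarrow\quad |v|_{n+1}\gtrsim a\,|v|_n .
\end{equation}

{\it Long fans.}
Write $x=\lambda+\lambda^{-1}$.
The slope $\infty$ is not an end invariant, so $x\ne\pm2$,
and $\lambda$ is locally a holomorphic function with $|\lambda|\asymp1$.
Put $N_r=y_{r+1}-\lambda^{-1}y_r$. By \eqref{Markoff},
\[
N_a=\lambda^aN_0,\qquad N_r\,(y_{r+1}-\lambda y_r)=-x^2 .
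\]
The second identity gives $|N_0|\asymp|N_a|\asymp1$.
Denote derivatives along $v$ by dots.
The first identity and \eqref{u0} give
\[
a\,|\dot\lambda|\lesssim|\dot N_0|+|\dot N_a|
\lesssim|v|_n+|v|_{n+1}+|\dot\lambda| .
\]
For large $a$ the last term can be absorbed.
Since $|\dot x|\lesssim|\dot\lambda|$, we obtain
\begin{equation}
\label{twist}
|u_\infty(v)|\lesssim\frac{|v|_n+|v|_{n+1}}{a}.
\end{equation}
If $\delta$ is small and $a$ is large, then $(X,Y)\in U^-$ and $(X-a,Y-a)\in U^+$.
So Lemma~\ref{cusp} gives
\[
\Phi_n(v)\le-c|v|_n^2+C|u_\infty(v)|^2,\qquad
\Phi_{n+1}(v)\ge c|v|_{n+1}^2-C|u_\infty(v)|^2 .
\]
Together with \eqref{twist}, these imply (1) and \eqref{gain}
for all $a$ at least some constant $A$.

{\it Short fans.}
Fix $a<A$, and first let $(X,Y)\in[-1,0]\times[a,a+1]$.
Write $w_r$ and $t_r$ for the data of the edge $\langle r,\infty\rangle$,
directed to the right. Adding the identities of Lemma~\ref{flux} along the fan gives
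\[
\Phi_{n+1}-\Phi_n=\im(w_0)|t_0|^2+2\sum_{r=1}^{a-1}\im(w_r)|t_r|^2+\im(w_a)|t_a|^2 .
\]
All the coefficients are positive by Lemma~\ref{closed-positive},
because neither end invariant is $\infty$.
The forms $t_0$ and $t_1$ are linearly independent,
so this Hermitian form is positive definite.
By compactness, it is uniformly positive definite
on a neighborhood of $[-1,0]\times[a,a+1]$ in $\EE$.
There are only finitely many such $a$, so (1) holds after shrinking $\delta$.
The norms $|\cdot|_n$ and $|\cdot|_{n+1}$ are comparable here, so \eqref{gain} holds too.

{\it Iteration.}
Suppose $\Phi_j(v)\ge0$. By (1), $\Phi_n(v)\ge0$ for $j\le n\le k$.
By (1) and \eqref{gain}, there is $c'>0$ such that
\[
\Phi_{n+1}(v)\ge(1+c')\Phi_n(v),\qquad
\Phi_{n+1}(v)\gtrsim|v|_{n+1}^2\gtrsim a_n^2|v|_n^2\gtrsim a_n^2\,\Phi_n(v).
\]
Hence $\Phi_{n+1}(v)\ge(1+a_n)^{2\kappa}\Phi_n(v)$ for some $0<\kappa\le1$.
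Multiply these inequalities for $j<n<k$,
and use $\Phi_{j+1}(v)\gtrsim a_j^2|v|_j^2$ and $\Phi_k(v)\lesssim|v|_k^2$.
This gives (2).
\end{proof}

\section{Application to the boundary of the quasifuchsian space}
\label{sec:application}

We now prove Theorem~\ref{Main2}.
In the space of projective structures,
the union $Z$ of the sets $\{X\}\times\partial B_X$ is a Borel set.
It is null by Theorem~\ref{Main1} and Fubini's theorem.
So $F(\HH\times\partial\HH)=\hol(Z)$ is null,
and so is its complex conjugate $F(\partial\HH\times\HH)$.
The points with a rational end invariant lie on the countably many curves $\phi(s)^2=4$.

It remains to treat the doubly degenerate points.
Each of them is carried by $PGL(2,\ZZ)$ into
\[
H=\{F(\nu^-,\nu^+)\mid \nu^\pm\text{ irrational},\ -1<\nu^-<0,\ \nu^+>1\}.
\]
So the following lemma completes the proof.

\begin{lemma}
The set $H$ has measure zero.
\end{lemma}

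\begin{proof}
We use the volume form $|\omega\wedge\bar\omega|$.
The closure of $H$ is a compact subset of $\DD$, so $\vol H<\infty$.
Suppose that $\vol H>0$.

{\it Step 1: choice of a point.}
For $\xi=F(\nu^-,\nu^+)\in H$, put $a(\xi)=\lfloor\nu^+\rfloor$.
Define $S\xi$ by applying $z\mapsto1/(z-a(\xi))$ to both end invariants.
Then $S$ is a bijection of $H$.
It is given piecewise by elements of $PGL(2,\ZZ)$, so it preserves volume.
The fans of the geodesic from $\nu^-$ to $\nu^+$ have lengths $a_j=a(S^j\xi)$,
and all of them are deep for $(\nu^-,\nu^+)$.

By \eqref{pivot}, the condition $a(\xi)\ge t$ implies $|\phi(\infty)^2-4|\lesssim t^{-2}$.
The differential of $\phi(\infty)^2$ does not vanish on the closure of $H$, by \eqref{u0}.
Hence $\vol\{a\ge t\}\lesssim t^{-4}$.
Let $\epsilon>0$ be a constant, to be specified in Step~2.
By the Borel--Cantelli lemma, there is $B$ for which
\[
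H_B=\{\xi\in H\mid a(S^{-j}\xi)\le B+\epsilon j\text{ for all }j\ge1\}
\]
has positive measure.
By Poincar\'e recurrence, we can choose a Lebesgue density point $\xi$ of $H$
such that $S^n\xi\in H_B$ for infinitely many $n>0$.
We consider only such $n$ below.

{\it Step 2: the changes of coordinates.}
In the notation of Section~\ref{sec:Markoff},
the change of coordinates across an edge is given,
up to integral linear maps, by the single formula
\[
\log(\phi_3/\phi_1)=\log(1+e^{2\tau})-\log(\phi_0/\phi_1),\qquad
\tau=\log(\phi_2/\phi_1).
\]
In each fan of $\xi$, the trace $x$ of the common vertex is bounded.
The neighboring traces $y_{r\pm1}$ are the roots of $t^2-xy_rt+x^2+y_r^2$,
and $|y_r|\ge1$. Hence $|y_{r+1}|\asymp|y_r|$.
It follows that $w_e$ is uniformly bounded along the chain.
So each of these changes of coordinates is holomorphic on a ball of definite radius
about $\xi$, with bounded first and second derivatives.

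For a point near $\xi$, let $z_j$ be its displacement from $\xi$
in the coordinates $z_{\sigma_j}$.
Let $D_{j,k}$ be the derivative of $z_j\mapsto z_k$ at $0$.
Composing $a_j$ changes of coordinates, we find a universal $M>1$ such that
\begin{equation}
\label{Taylor}
z_{j+1}=D_{j,j+1}z_j+E_j,\qquad |E_j|\le M^{a_j}|z_j|^2
\end{equation}
whenever $|z_j|\le M^{-a_j}$.
We take $\epsilon$ so small that $M^\epsilon<2^\kappa$.

{\it Step 3: the linear part.}
Choose nonzero vectors $v^+,v^-$ at $\xi$ with $\Phi_{-1}(v^+)=0$ and $\Phi_{n+1}(v^-)=0$.
Key Lemma~\ref{key}(1) gives
\[
\Phi_j(v^+)\asymp|v^+|_j^2,\qquad -\Phi_j(v^-)\asymp|v^-|_j^2
\qquad(0\le j\le n).
\]
So the angle between $v^+$ and $v^-$ for $|\cdot|_j$ is bounded below.
Since $\Phi_j$ increases with $j$,
we also have $|v^-|_k\lesssim|v^-|_j$ and $|v^+|_j\lesssim|v^+|_k$ for $j\le k$.
Therefore $\|D_{j,k}\|\asymp|v^+|_k/|v^+|_j$.
Put $\rho_j=\|D_{0,j}\|/\|D_{0,n}\|$.
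Using Key Lemma~\ref{key}(2), we obtain
\begin{equation}
\label{linear}
\|D_{j,k}\|\asymp\rho_k/\rho_j,\qquad \rho_j\lesssim 2^{-\kappa(k-j)}\rho_k
\qquad(0\le j\le k\le n).
\end{equation}
Since $\rho_n=1$ and $a_j\le B+\epsilon(n-j)$, it follows that
\begin{equation}
\label{sum}
\sum_{j<n}M^{a_j}\rho_j\le C_B,
\end{equation}
where $j$ runs from $0$ and $C_B$ is independent of $n$.

{\it Step 4: rescaling.}
We claim that there is $\theta>0$, independent of $n$, such that
$|z_0|\le\theta\rho_0$ implies $|z_k|\le2\theta\rho_k$ for $0\le k\le n$.
Suppose that the conclusion holds for all $j<k$.
If $2\theta C_B\le1$, then \eqref{sum} allows us to apply \eqref{Taylor} for these $j$, so
\[
z_k=D_{0,k}z_0+\sum_{j<k}D_{j+1,k}E_j .
\]
The first term has norm at most $\theta\rho_k$.
By \eqref{linear} and \eqref{sum}, the norm of the sum is at most a constant times
\[
\sum_{j<k}\frac{\rho_k}{\rho_{j+1}}\,M^{a_j}\theta^2\rho_j^2\lesssim C_B\,\theta^2\rho_k .
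\]
For small $\theta$ this is at most $\theta\rho_k$, and the claim follows by induction.

Define $G_n(\zeta)$, for $\zeta\in\CC^2$ with $|\zeta|<\theta$, as follows.
Take the point of $\XX$ with $z_0=\rho_0\zeta$,
and change its marking by an orientation-preserving mapping class
which sends $\sigma_n$ to a fixed triangle.
By Lemma~\ref{compact} and its proof, the points $G_n(0)$ lie in a compact subset of $\DD$
whose end invariants all belong to $\partial\HH$.
In the coordinates of the fixed triangle we have
$|G_n(\zeta)-G_n(0)|\le2\theta$ and $\|DG_n(0)\|=1$.
After shrinking $\theta$, a subsequence therefore converges
to a nonconstant holomorphic map $G$ from the ball to $\XX$.

Now $\rho_0\to0$ as $n\to\infty$, and $\xi$ is a density point of $H\subset\DD$.
So the proportion of the ball which $G_n$ maps into $\DD$ tends to $1$.
Since $\DD$ is closed, $G$ maps the whole ball into $\DD$.
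The members of a holomorphic family of discrete faithful representations
are quasiconformally conjugate to one another \cite{Bers2, Sullivan}.
A quasiconformal conjugacy preserves end invariants in $\partial\HH$,
and both end invariants of $G(0)$ lie there.
So $G$ is constant by Theorem~\ref{Minsky}, a contradiction.
\end{proof}

\section{Further discussion}
\label{sec:discussion}

Boundaries of H\"older domains are conformally removable,
by Jones and Smirnov \cite{Jones-Smirnov}.
So Theorem~\ref{Main1} implies that a homeomorphism of the sphere
which is conformal off a Bers boundary is a M\"obius transformation.

Our constants come from compactness, and we obtain no numerical value for $d_0$.
Nor do we prove a lower bound for the dimension beyond the trivial one.
The pictures suggest the following.

\begin{conjecture}
The boundaries of the Bers slices and of the Maskit slice
all have the same Hausdorff dimension, and it is greater than $1$.
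\end{conjecture}

The proof uses the existence of a positively oriented layered triangulation
between the two end invariants.
We know of no such structure for surfaces of higher complexity,
and we do not know whether Theorem~\ref{Main2} holds for them.

\end{document}
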